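\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\confdim}{\mathcal{C}\dim}
\newcommand{\powdim}{\mathcal{C}\dim_{\mathrm{pow}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\err}{err}
\begin{document}

\title{Conformal dimension:\\ Cantor sets and measures in general metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hakobyan bounded conformal dimension from below in two ways, by Cantor sets with sparse gaps and by systems of measures. We replace both of his conditions by necessary and sufficient ones. The main result is a formula for the conformal Hausdorff dimension of every separable metric space which is Borel in its completion. No doubling, compactness or uniform perfectness is assumed. As applications we describe the spaces of finite packing dimension whose conformal dimension vanishes, give a criterion for the minimality of an arbitrary subset of the line in terms of binary digits, and answer two questions of Hakobyan about products.
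\end{abstract}

\section{Introduction}

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ of a metric space $(X,d)$ in a metric space $(Y,d_Y)$ is \textit{$\eta$-quasisymmetric} if
$$d(x,y)\le t\,d(x,z)\quad\Longrightarrow\quad d_Y(f(x),f(y))\le\eta(t)\,d_Y(f(x),f(z)).$$
It is \textit{power quasisymmetric} if one can take $\eta(t)=C\max\{t^K,t^{1/K}\}$. Pansu's \textit{conformal dimension} $\confdim X$ is the infimum of $\dim_Hf(X)$ over all quasisymmetric $f$, see \cite{Pansu}, and $X$ is \textit{minimal} if $\confdim X=\dim_HX$. We write $\powdim X$ for the infimum over power quasisymmetric maps. The two numbers agree when $X$ is uniformly perfect.

The classical lower bounds for $\confdim X$ come from families of curves \cite{Pansu,Tyson}. Bishop and Tyson \cite{BT} found minimal Cantor sets, and Hakobyan \cite{Hak} found minimal subsets of $\bR$ of zero length. He proved two general theorems. By the first \cite[Theorem 3.2]{Hak}, a Cantor set whose gaps are small at most scales has $\powdim\ge1$. By the second \cite[Theorem 5.5]{Hak}, a lower bound holds for a doubling measure space carrying a system of measures which has positive modulus in the sense of Fuglede \cite{Fug}, lives on sets of conformal dimension at least one, and satisfies certain growth conditions. Both theorems were extended by Binder, Hakobyan and Li \cite{BHL} in their work on the Brownian graph. For self-maps of the line, minimality has been verified for increasingly general Moran sets, see \cite{HuWen,WW,XZ,LLL}.

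All of these conditions are only sufficient. Exact descriptions by combinatorial modulus are known for the Ahlfors regular and Assouad versions of conformal dimension of compact doubling spaces \cite{CP,Mur}, following Keith and Laakso \cite{KL}. They apply to $\confdim X$ when $X$ is quasi-self-similar \cite{EB}. In this paper we describe $\confdim X$ itself, without assuming any homogeneity.

We need two definitions. Let $F\subset X$, $x\in F$ and $0<\eps<1$. An integer $j\ge1$ is an \textit{$\eps$-break} of $F$ at $x$ if there is no sequence $x=x_0,x_1,\dots,x_m$ in $F$ with
$$d(x_i,x_{i+1})\le\eps2^{-j}\ \text{ for all }i,\qquad d(x_0,x_m)\ge2^{-j}.$$
Let $\beta^\eps_n(F,x)$ be the number of $\eps$-breaks $j\le n$. This number can only grow when $\eps$ decreases.

The second definition matters only for maps which are not power quasisymmetric. For $S\subset X$ put $\gap S=\dist(S,X\setminus S)$ and $\Delta(S)=\gap S/\diam S$. We call $S$ an \textit{island} if $0<2\diam S\le\gap S\le1$. A \textit{penalty} is a nondecreasing function $\varphi:[2,\infty)\to[0,\infty)$. It determines the finite sums
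$$\Phi_n(x)=\sum\big\{\varphi(\Delta(S)):\ S\text{ is an island},\ x\in S,\ \gap S\ge2^{1-n}\big\}.$$

\begin{theorem}\label{A}
Let $X$ be a separable metric space which is a Borel subset of its completion. Then $\confdim X$ is the supremum of the numbers $p>0$ with the following property, where $\sup\emptyset=0$.
\begin{itemize}
\item[$(M_p)$] For every $\eps\in(0,1)$, every penalty $\varphi$ and every finite Borel measure $\nu$ on $X$ there is a probability measure $\la$ with compact support $F\subset X$ such that, at every $x\in F$ and for all $n\ge n(x)$,
\begin{equation}\label{main}
\nu(B(x,2^{-n}))\le\la(B(x,2^{-n}))^p\;2^{\,\eps n-\beta^\eps_n(F,x)/\eps-\Phi_n(x)}.
\end{equation}
\end{itemize}
If only $\varphi=0$ is allowed, the supremum equals $\powdim X$.
\end{theorem}

A nonseparable space has infinite conformal dimension, so the theorem settles the case of every complete metric space. Property $(M_p)$ is not literally the positivity of a Fuglede modulus, but it is modeled on it. Fuglede showed that a system of measures has zero $p$-modulus exactly when a single density $\rho\in L^p(\mu)$ has infinite integral against all of them. In $(M_p)$ the measure $\nu$ takes the place of $\rho^p\,d\mu$, and no single $\nu$ is allowed to dominate all measures $\la$ on sets with few breaks.

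To decide whether the conformal dimension vanishes, the measures can be dropped. The result is a converse to Hakobyan's first theorem.

\begin{theorem}\label{B}
Let $X$ be as in Theorem \ref{A} and have finite packing dimension. Suppose that for every $\eps\in(0,1)$ and every penalty $\varphi$ there is a nonempty compact $F\subset X$ with
\begin{equation}\label{sparse}
\limsup_{n\to\infty}\frac{\beta^\eps_n(F,x)+\Phi_n(x)}{n}\le\eps\qquad\text{for all }x\in F.
\end{equation}
Then $\confdim X\ge1$. Otherwise $\confdim X=0$. The same holds for $\powdim X$ if only $\varphi=0$ is allowed.
\end{theorem}

That there are no values between $0$ and $1$ is Kovalev's theorem \cite{Kov}. The new point is the condition that separates the two cases. The Borel hypothesis and the hypothesis on packing dimension cannot be omitted, nor can the islands, see Remark \ref{sharp}.

On the line the criterion can be read off from binary digits, and it then holds for all sets. Let $I_n(x)$ be the dyadic interval $[i2^{-n},(i+1)2^{-n})$ containing $x$. A \textit{predictor} $\pi$ assigns to each dyadic interval of length at most $1$ one of its two halves. The number of its errors is
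$$\err_n(x)=\#\{0\le j<n:\ I_{j+1}(x)\ne\pi(I_j(x))\}.$$

\begin{theorem}\label{C}
For a nonempty set $E\subset\bR$ the following are equivalent.
\begin{itemize}
\item[(a)] $\dim_Hg(E)=1$ for every quasisymmetric $g:\bR\to\bR$.
\item[(b)] $\powdim E=1$.
\item[(c)] $\inf_{x\in E}\limsup_{n}\err_n(x)/n=0$ for every predictor.
\end{itemize}
Moreover, $\confdim E=1$ if and only if (c) holds with $\err_n+\Phi_n$ in place of $\err_n$, for every penalty, the islands being those of $E$.
\end{theorem}

It follows that \textit{every} subset of $\bR$ of conformal dimension $1$ contains a set of zero length and conformal dimension $1$ (Corollary \ref{null}). One such set was constructed in \cite[Theorem 1.1]{Hak}. We also show that $\powdim$ is stable under finite unions of closed sets, and that a product of two non-minimal sets of dimension $1/2$ can be minimal of dimension $1$.

The lower bound in Theorem \ref{A} develops the estimates for small and large gaps in \cite{Hak}. The upper bound comes from an infinite game. Games for Hausdorff dimension were introduced by Das, Fishman, Simmons and Urba\'nski \cite{DFSU}, see also \cite{CFJ}. The passage from weights on balls to a metric follows the scheme of \cite{KL,CP}, which was adapted to non-doubling spaces by Miller and Tian \cite{MT} and by Qiu and Wang \cite{QW}. Here the weights are produced by a winning strategy, and the main difficulty is to control them at every point of a space that need not be locally compact.

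Section \ref{Background} collects preliminaries. In Section \ref{Measures} we state the lower and upper bounds and deduce Theorems \ref{A} and \ref{B} and their corollaries. The bounds are proved in Sections \ref{Lower} and \ref{Upper}. Section \ref{Line} treats subsets of the line.

\section{Background}\label{Background}

Balls are open, and refer to the metric $d$ unless a subscript says otherwise. Logarithms are to the base $2$. A second metric on $X$ is \textit{(power) quasisymmetric} if the identity map from $(X,d)$ is. Given an integer $L$, we always write
$$N=2^L,\qquad r_k=N^{-k}\quad(k\in\bZ).$$

We use the following facts from \cite{TV,H}. A quasisymmetric embedding of a uniformly perfect space is power quasisymmetric. An $\eta$-quasisymmetric embedding extends to an $\eta$-quasisymmetric embedding between the completions. If $\omega$ is a doubling measure on $\bR$, then $x\mapsto\int_0^xd\omega$ is quasisymmetric.

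We also use Martin's theorem \cite[Theorem 20.5]{Kec}. Let two players alternately make infinitely many moves from an arbitrary set, with perfect information. If the set of plays won by the first player is Borel in the product of the discrete topologies, then one of the players has a winning strategy.

If two islands meet and $\diam S\le\diam S'$, then $\diam S<\gap S'$, so $S\subset S'$. Thus the islands containing a given point are nested, and
\begin{equation}\label{nested}
S\subsetneq S'\quad\Longrightarrow\quad\gap S\le\diam S'\le\tfrac12\gap S'.
\end{equation}
In particular $\Phi_n(x)$ has finitely many terms. The function $\Phi_n$ is constant on balls of radius $2^{1-n}$. Islands are open and closed, so the islands of a dense subset of $X$ are the traces of the islands of $X$, with the same diameters and gaps.

\begin{lemma}\label{packing}
If $X$ has finite packing dimension, there are $\kappa<\infty$ and a finite measure $\nu$ on $X$ such that $\nu(B(x,2^{-n}))\ge2^{-\kappa n}$ for every $x\in X$ and all $n\ge n(x)$.
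\end{lemma}

\begin{proof}
For some $\kappa$ we can write $X=\bigcup_{i\ge1}X_i$, where for $n\ge n_i$ the set $X_i$ is covered by at most $2^{(\kappa-2)n}$ balls of radius $2^{-n}$. Give the center of each of these balls the mass $2^{-i-(\kappa-1)n}$.
\end{proof}

\section{Measures and conformal dimension}\label{Measures}

Theorem \ref{A} is the combination of two statements.

\begin{proposition}\label{lower}
Let $X$ be any metric space and $f$ a quasisymmetric embedding of $X$ with $\dim_Hf(X)<p<\infty$. Then there are $\eps\in(0,1)$, a penalty $\varphi$ and a finite Borel measure $\nu$ with the following property. For every nonempty compact $F\subset X$ and every finite Borel measure $\la$ on $X$, the points at which \eqref{main} fails for infinitely many $n$ are dense in $F$. If $f$ is power quasisymmetric, one can take $\varphi=0$.
\end{proposition}

\begin{proposition}\label{upper}
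Let $X$ be as in Theorem \ref{A}, and suppose that $(M_p)$ fails for some triple $\eps,\varphi,\nu$. Then $X$ has a quasisymmetric metric of Hausdorff dimension at most $p$. If $\varphi=0$, this metric is power quasisymmetric.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{lower}, $(M_p)$ fails for $p>\confdim X$. By Proposition \ref{upper}, it holds for $0<p<\confdim X$. The same argument applies to $\powdim X$ with $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose $\dim_Hf(X)<1$. Apply Proposition \ref{lower} with $p=1$ and $\la=\nu$. Every nonempty compact $F$ then has a point with $\beta^\eps_n(F,x)/\eps+\Phi_n(x)>\eps n$ for infinitely many $n$. So no $F$ satisfies \eqref{sparse} with $\eps^2/2$ in place of $\eps$. This half of the proof needs no hypothesis on $X$.

Conversely, if $\confdim X>0$, then $(M_p)$ holds for some $p>0$. Given $\eps$ and $\varphi$, apply it to the measure $\nu$ of Lemma \ref{packing}, the number $\eps'=\eps/(\kappa+1)$ and the penalty $\varphi/\eps'$. Since $\la\le1$, we get $\beta^{\eps'}_n(F,x)+\Phi_n(x)\le\eps'(\kappa+1)n$ for $x\in F$ and large $n$. This implies \eqref{sparse}. For $\powdim X$ take $\varphi=0$ throughout.
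\end{proof}

\begin{corollary}
If $X$ is as in Theorem \ref{A} and is the union of closed sets $X_1,\dots,X_m$, then $\powdim X=\max_i\powdim X_i$. If the $X_i$ are uniformly perfect, then also $\confdim X=\max_i\confdim X_i$.
\end{corollary}

\begin{proof}
Both dimensions are monotone and $\confdim\le\powdim$, so it suffices to show that $\powdim X\le p$ whenever $p>\max_i\powdim X_i$. Let $\eps_i,\nu_i$ be given by Proposition \ref{lower} for $X_i$. Put $\nu=\sum\nu_i$ and take $0<\eps<\min\eps_i$.

Let $\la$ be a probability measure with compact support $F$. Some nonempty relatively open set $U\subset F$ lies in a single $X_i$. Proposition \ref{lower}, applied to $\overline U$ and the restriction of $\la$ to $X_i$, gives a point $x\in U$. Near $x$ the sets $\overline U$ and $F$ coincide, so their breaks at $x$ agree with finitely many exceptions. Since $\eps<\eps_i$, inequality \eqref{main} for $F,\la,\nu,\eps$ and $\varphi=0$ fails at $x$ infinitely often. Now apply Proposition \ref{upper}.
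\end{proof}

Closedness is needed: by Tukia's theorem \cite{Tukia} and \cite{Kov}, an interval is the union of two sets of conformal dimension $0$.

The introduction of \cite{Hak} asks whether a minimal product must have a minimal factor, and whether a product of two sets of dimension less than $1$ can have conformal dimension at least $1$. The next corollary answers both questions.

\begin{corollary}
There are compact sets $X,Y\subset\bR$ of Hausdorff dimension $1/2$ and conformal dimension $0$ such that $\confdim(X\times Y)=\dim_H(X\times Y)=1$.
\end{corollary}

\begin{proof}
Let $P$ be the set of positive integers $k$ for which $\lfloor\sqrt k\rfloor$ is even. Let $X$ consist of the sums $\sum_{k\in P}a_k2^{-k}$ and $Y$ of the sums $\sum_{k\ge1,\,k\notin P}a_k2^{-k}$, with $a_k\in\{0,1\}$. As $P$ has density $1/2$, both sets have dimension $1/2$, and so conformal dimension $0$ by \cite{Kov}. The product $F=X\times Y$ is covered by $2^n$ squares of side $2^{-n}$, so $\dim_HF\le1$. Changing the digit $a_k$ moves a point of $F$ by exactly $2^{-k}$, so $F$ is uniformly perfect.

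Let $2^{-m}\le\eps$. If $j-1,\dots,j+m$ all lie in $P$, or all lie outside $P$, then varying these digits gives a progression through $x\in F$ with step $2^{-j-m}$ and length at least $2^{1-j}$. So $j$ is not an $\eps$-break. Hence $\beta^\eps_n(F,x)=O(\sqrt n)$, and Theorem \ref{B} applies.
\end{proof}

\begin{remark}\label{thick}
The sets treated in the proof of \cite[Theorem 3.2]{Hak} satisfy \eqref{sparse} with $F=X$ and $\varphi=0$. At step $n$ of their construction each remaining interval $I$ loses a gap of length at most $c_n|I|$, the two pieces left have length ratio at most $M$, and $\sum_{i\le n}\log\frac1{1-c_i}=o(n)$.

Given $\eps$, there are $m$ and $a\le1/2$ such that, if $c_n,\dots,c_{n+m}<a$, then $I$ contains no gap longer than $\eps|I|/(4+4M)$. If $I'$ is the piece of $I$ containing $x$, then no $j$ with $|I'|/2<2^{-j}\le|I|/2$ is a break. The other steps $n$ have density zero, and each accounts for at most $1+\log\frac{1+M}{1-c_n}$ values of $j$. As every step shrinks lengths by a factor at most $M/(M+1)$, we get $\beta_n^\eps=o(n)$.
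\end{remark}

\begin{remark}\label{sharp}
(i) The Borel hypothesis cannot be omitted. A Bernstein set $X\subset\bR$ has conformal dimension $1$, since it is dense and every Borel set containing it has countable complement. But each nonempty compact $F\subset X$ is countable, so it has an isolated point, where all large $j$ are breaks. Thus \eqref{sparse} fails, and so does every $(M_p)$.

(ii) Theorem \ref{B} needs a bound on the dimension. Give $\prod_{k\ge1}\{0,\dots,k\}$ the metric $2^{-k}$, where $k$ is the first place at which two sequences differ. Every $j$ is a break. But this space is uniformly perfect and has infinite Hausdorff dimension, so its conformal dimension is infinite, quasisymmetric maps on it being bi-H\"older.

(iii) The islands cannot be omitted. Remove middle parts of relative length $c_i=1/(i+1)$, except that $c_i=1-i^{-2}$ for $i=2,4,8,\dots$ By Remark \ref{thick} the resulting Cantor set has $\powdim=1$. Its pieces of generation $i=2^k$ are islands with $\Delta\ge i$ and gap at least $2^{-Ci}$. So \eqref{sparse} fails for $\varphi(\Delta)=\Delta$ and small $\eps$, and the conformal dimension is $0$.
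\end{remark}

\section{Proof of Proposition \ref{lower}}\label{Lower}

We may assume that $X$ has more than one point. Let $f$ be $\eta$-quasisymmetric, and note that $\eta(1)\ge1$. Put $\rho(x,y)=d_Y(f(x),f(y))$. Fix $q$ with $\dim_Hf(X)<q<p$, and let $s=q/p<1$. For $0<r<\frac12\diam X$ define
$$\ell(x,r)=\inf\{\rho(x,z):\ d(x,z)\ge r\}\in(0,\infty).$$
This is nondecreasing in $r$, and $B_\rho(x,\ell(x,r))\subset B(x,r)$.

\subsection{Construction of the measure}

There are balls $B_\rho(a_i,t_i)$ with $\sum t_i^q<\infty$ such that every point of $X$ lies in infinitely many of them. Let $\nu=\sum t_i^q\delta_{a_i}$. Then for every $x$ there are arbitrarily small $t$ with $\nu(B_\rho(x,t))\ge t^q$.

If $x$ is isolated in $X$, then $\nu(\{x\})>0$ and $\beta^\eps_n(F,x)=n-O(1)$. So \eqref{main} fails at $x$ for all large $n$, whatever $\eps$, $\varphi$ and $\la$ are.

If $x$ is not isolated, then $\ell(x,r)\to0$ as $r\to0$. For each $t$ as above, take the largest $n$ with $\ell(x,2^{-n})\ge t$. This gives
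\begin{equation}\label{nu}
\nu(B(x,2^{-n}))\ge\ell(x,2^{-n-1})^q\qquad\text{for infinitely many }n.
\end{equation}

\subsection{Large gaps}

\begin{lemma}\label{drop}
Let $t\ge1$. Either $\ell(x,r)\le\eta(10t)\,\ell(x,r/t)$, or the set $S=B(x,r)$ satisfies
$$\diam S\ge r/t,\qquad\gap S\ge4r,\qquad\ell(x,r)\le\eta(5t\Delta(S))\,\ell(x,r/t).$$
\end{lemma}

\begin{proof}
If no $z$ satisfies $r/t\le d(x,z)<r$, the two values of $\ell$ are equal. Otherwise $\diam S\ge r/t$. Let $R=\dist(x,X\setminus S)\ge r$ and choose $z\notin S$ with $d(x,z)<2R$. Comparing $z$ with any $z'$ such that $d(x,z')\ge r/t$ gives $\ell(x,r)\le\eta(2Rt/r)\,\ell(x,r/t)$. If $R\le5r$ we are done. If $R>5r$, then $\gap S\ge R-r\ge4R/5>4r$ and $\diam S\le2r$, so $2R/r\le5\Delta(S)$.
\end{proof}

\subsection{Small gaps}

\begin{lemma}\label{chain}
There is $L\ge4$, depending only on $\eta$ and $s$, with the following property. Let $y_0,\dots,y_m$ satisfy $d(y_i,y_{i+1})\le r/N$ and $d(y_0,y_i)<r/4\le d(y_0,y_m)$ for $i<m$. Then there is $Z\subset\{y_0,\dots,y_m\}$ such that the balls $B(y,r/N)$, $y\in Z$, are disjoint subsets of $B(y_0,r)$ and
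$$\sum_{y\in Z}\ell(y,r/N)^s\ge2\eta(40)\,\ell(y_0,r/4)^s.$$
\end{lemma}

\begin{proof}
Let $Z$ be a maximal subset with mutual distances at least $2r/N$. The assertion about the balls is clear. Put $D=\rho(y_0,y_m)\ge\ell(y_0,r/4)$. Any two consecutive points $y_i,y_{i+1}$ lie in a common ball $B(y,3r/N)$ with $y\in Z$. Joining $y_0$ to $y_m$ through distinct balls of this kind, we find
$$D\le\sum_{y\in Z}\diam_\rho B(y,3r/N)\le2\eta(3)\sum_{y\in Z}\ell(y,r/N).$$

Given $y\in Z$, let $y^*\in\{y_0,y_m\}$ satisfy $d(y,y^*)\ge r/8$. Walking along the sequence from $y$ towards $y^*$, we meet a point $y'$ with $r/N\le d(y,y')<2r/N$. Also $d(y,y^*)\le3d(y_0,y_m)$. Hence
$$\ell(y,r/N)\le\rho(y,y')\le\eta(16/N)\rho(y,y^*)\le\eta(16/N)\eta(3)D.$$
The two estimates give
$$\sum_{y\in Z}\ell(y,r/N)^s\ge\frac{D^s}{2\eta(3)\,\big(\eta(16/N)\eta(3)\big)^{1-s}}.$$
Since $s<1$, the denominator tends to $0$ as $N\to\infty$.
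\end{proof}

\subsection{Construction of the point}

Fix this $L$, and put $\psi(\Delta)=\log\eta(20N\Delta)$. For $1\le t\le4N$, Lemma \ref{drop} says that
\begin{equation}\label{charge}
\ell(x,r)\le\eta(10t)\,2^{\sigma}\,\ell(x,r/t),
\end{equation}
where either $\sigma=0$, or $\sigma=\psi(\Delta(S))$ for $S=B(x,r)$. In the second case we say that $S$ is \textit{charged}.

Let $F$ and $\la$ be given. Take any large $k_0$ and any $x_{k_0}\in F$. We choose points $x_j\in F$ inductively, keeping track of
$$Q_j=\frac{\la(B(x_j,r_j))}{\ell(x_j,r_j)^s}.$$
Call $j$ \textit{good} if some sequence in $F$ with steps at most $r_{j+1}$ leads from $x_j$ to a point outside $B(x_j,r_j/4)$. In that case stop the sequence at the first such point, apply Lemma \ref{chain} with $r=r_j$, and let $x_{j+1}\in Z$ minimize $Q_{j+1}$. The least of several fractions is at most the sum of the numerators divided by the sum of the denominators. So, by \eqref{charge} with $t=4$,
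$$Q_{j+1}\le\frac{\la(B(x_j,r_j))}{2\eta(40)\,\ell(x_j,r_j/4)^s}\le2^{\sigma_j-1}Q_j.$$
If $j$ is not good, put $x_{j+1}=x_j$. By \eqref{charge} with $t=N$, we then have $Q_{j+1}\le\eta(10N)2^{\sigma_j}Q_j$.

Since $d(x_j,x_{j+1})\le r_j/4+r_{j+1}$, the points converge to some $x\in F$, and $d(x,x_j)<r_j/2$. The points $x$ obtained in this way are dense in $F$. We may assume that $x$ is not isolated in $X$. From now on the constants in $O(1)$ may depend on $x$, but not on $n$.

If $j$ is not good, then $jL+1$ is a $1/N$-break of $F$ at $x$. Indeed, in this case $d(x_j,x)<r_{j+1}/2$. So a sequence from $x$ with steps at most $r_{j+1}/2$ which reaches distance $r_j/2$, preceded by $x_j$, would make $j$ good.

Let $kL<n\le(k+1)L$ with $k\ge k_0$. Then $B(x,2^{-n})\subset B(x_k,r_k)$. If $d(x,z)\ge2r_k$, then $r_k\le d(x_k,z)\le2d(x,z)$, so $\ell(x_k,r_k)\le\eta(2)\ell(x,2r_k)$. One more use of \eqref{charge} gives $\ell(x,2r_k)\le\eta(40N)2^{\sigma'}\ell(x,2^{-n-1})$. Altogether,
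\begin{equation}\label{lambda}
\la(B(x,2^{-n}))\le\ell(x,2^{-n-1})^s\;2^{-n/L+C_0\beta_n^{1/N}(F,x)+\Sigma_n+O(1)},
\end{equation}
where $C_0=\log(2\eta(10N))$ and $\Sigma_n=\sigma'+\sum_{k_0\le j<k}\sigma_j$.

Every set charged in $\Sigma_n$ contains $x$, has gap at least $2^{1-n}$ and has diameter at least $2^{-n-1}$. The set charged at step $j$ has diameter in $[r_{j+1},2r_j]$, so no set is charged more than three times in $\Sigma_n$. As $x$ is not isolated, sets containing $x$ with small enough diameter have gap at most $1$. So all charged sets are islands, apart from those of finitely many steps. With $\varphi=3p\psi$ we obtain
$$p\Sigma_n\le\Phi_n(x)+O(1).$$

If $f$ is power quasisymmetric, we estimate $\Sigma_n$ differently. Now $\psi(\Delta)\le C\log\Delta$ for $\Delta\ge2$. For a charged island $S$ there are at least $\frac12\log\Delta(S)$ integers $j$ with $\diam S<2^{-j}\le\gap S$. They satisfy $0\le j\le n$, and the positive ones are $1/N$-breaks at $x$. By \eqref{nested}, different islands give different integers. Hence $\Sigma_n\le6C\beta_n^{1/N}(F,x)+O(1)$. We absorb this term in $C_0$ and take $\varphi=0$.

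In both cases, raising \eqref{lambda} to the power $p$ and using \eqref{nu} gives
$$\nu(B(x,2^{-n}))\ge\la(B(x,2^{-n}))^p\;2^{\,pn/L-pC_0\beta_n^{1/N}(F,x)-\Phi_n(x)-O(1)}$$
for infinitely many $n$, and the left side is positive. The proposition follows with any $\eps<\min\{1/N,\,p/L,\,1/(pC_0)\}$.\qed

\section{Proof of Proposition \ref{upper}}\label{Upper}

\subsection{Shrinking the islands}

The following lemma reduces the problem to the construction of a power quasisymmetric metric.

\begin{lemma}\label{cover}
Let $\rho$ be a quasisymmetric metric on a separable space $X$. Let $p,\gamma>0$, let $\varphi$ be a penalty and $\nu$ a finite Borel measure. Suppose that for every $x\in X$ there are infinitely many $n$ with
\begin{equation}\label{small}
\rho(x,y)^p\le2^{\Phi_n(x)-\gamma n}\,\nu(B(x,2^{-n}))\qquad\text{for all }y\in B(x,2^{1-n}).
\end{equation}
Then there is a quasisymmetric metric $\rho'$ with $\dim_H(X,\rho')\le p$. If $\varphi=0$, then $\rho'=\rho$.
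\end{lemma}

\begin{proof}
Let $\rho$ be $\eta$-quasisymmetric. For $x\ne y$ let $P(x,y)$ be the sum of $\varphi(\Delta(S))/p$ over the islands containing both points. Put $\tilde\rho=2^{-P}\rho$ and $\tilde\rho(x,x)=0$. Let $\rho'(x,y)$ be the infimum of $\sum\tilde\rho(u_i,u_{i+1})$ over finite sequences $x=u_0,\dots,u_m=y$. We claim that
\begin{equation}\label{compare}
\rho'\le\tilde\rho\le(1+4\eta(1))\rho'.
\end{equation}

Fix such a sequence, with $x\neq y$. Let $P_0\le P(x,y)$ be the sum of $\varphi(\Delta(S))/p$ over the islands containing the whole sequence. Call two terms equivalent if they are equal, or lie in an island which does not contain the whole sequence. Since intersecting islands are nested, this is an equivalence relation, it has at least two classes, and each class with more than one point lies in an island which misses the other classes.

Split the sequence into maximal runs of equivalent terms. A step between two runs has $\tilde\rho=2^{-P_0}\rho$. If $S$ is an island, $u\in S$ and $v\notin S$, then $\diam_\rho S\le2\eta(1)\rho(u,v)$. So the $\rho$-diameter of a run is at most $2\eta(1)$ times the $\rho$-length of an adjacent step between runs. Hence $\rho(x,y)$ is at most $1+4\eta(1)$ times the total $\rho$-length of the steps between runs. Multiplying by $2^{-P_0}$ proves \eqref{compare}. In particular $\rho'$ is a metric.

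Suppose $0<d(x,y)\le t\,d(x,z)$. By \eqref{nested}, the product of the numbers $\Delta(S)$ over the islands which contain $x$ and $z$ but not $y$ is at most $t$, if there are any such islands. Thus $P(x,z)-P(x,y)$ is at most $0$ for $t<2$, and at most $p^{-1}\varphi(t)\log t$ for $t\ge2$. With \eqref{compare} this shows that $\rho'$ is quasisymmetric.

Let $X_n$ be the set of points satisfying \eqref{small} for a given $n$. Every island counted in $\Phi_n(x)$ contains $B(x,2^{1-n})$. So for $x\in X_n$ this ball has $\rho'$-diameter at most $2(2^{-\gamma n}\nu(B(x,2^{-n})))^{1/p}$. Choose a maximal subset of $X_n$ with mutual distances at least $2^{1-n}$. The balls of radius $2^{-n}$ about its points are disjoint, and those of radius $2^{1-n}$ cover $X_n$. The $p$-th powers of the $\rho'$-diameters of the latter add up to at most $2^{p-\gamma n}\nu(X)$. Since $X=\bigcup_{n\ge m}X_n$ for every $m$, the $p$-dimensional Hausdorff measure of $(X,\rho')$ is zero.
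\end{proof}

\subsection{The game}

Let $(M_p)$ fail for $\eps,\varphi,\nu$. Put $c=10+\log(1/\eps)$, and fix $L\ge9$ so large that
$$\frac{c}{\eps L}\le\frac\eps4,\qquad A:=\frac L{p\eps}\ge1.$$
A \textit{$k$-chain at $y$} is a sequence $u_0,\dots,u_m$ in $B(y,4r_k)$ with $d(u_i,u_{i+1})\le7r_{k+1}$ and $d(u_0,u_m)\ge r_k/10$.

The players are Builder and Chooser. Builder opens with a point $y_0\in X$. In round $k=0,1,\dots$ he does one of two things.
\begin{itemize}
\item He \textit{jumps} to a point $y_{k+1}\in B(y_k,4r_k)$ of his choice. The round costs $A$.
\item He \textit{offers} a $k$-chain $u_0,\dots,u_m$ at $y_k$, together with positive weights $t_0,\dots,t_m$ of sum $1$. Chooser picks an index $i$, and $y_{k+1}=u_i$. The round costs $\log(1/t_i)$.
\end{itemize}
Let $T_k$ be the total cost of the first $k$ rounds. The points $y_k$ converge to a point $x$ of the completion, and $d(x,y_k)<5r_k$. Builder wins if $x\in X$ and, for all large $n$,
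\begin{equation}\label{win}
\nu(B(x,2^{-n}))\le2^{-pT_{k+2}+\eps n/2-\Phi_n(x)},\qquad k=\lfloor n/L\rfloor.
\end{equation}
The limit $x$ and the costs depend continuously on the play, $\Phi_n$ is locally constant, and $x\mapsto\nu(B(x,r))$ is lower semicontinuous. As $X$ is Borel in its completion, the game is determined.

\begin{lemma}
Chooser has a winning strategy.
\end{lemma}

\begin{proof}
Otherwise Builder has one. The plays that follow it are the branches of a finitely branching tree, so their limits form a compact set $F\subset X$. Let Chooser pick each index $i$ with probability $t_i$, and let $\la$ be the law of the limit. Its support is $F$.

Fix $x\in F$ and a play with limit $x$. Suppose that round $j$ is an offer $u_0,\dots,u_m$. Each $u_i$ is within $5r_{j+1}$ of a point of $F$, and for the chosen index we take this point to be $x$. These points form a sequence through $x$ with steps at most $17r_{j+1}$. One of its ends is at distance at least $r_j/20-5r_{j+1}\ge r_j/32$ from $x$. So no integer in $[jL+5,\,(j+1)L-5-\log(1/\eps)]$ is an $\eps$-break, and $(jL,(j+1)L]$ contains at most $c$ breaks.

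Let $k=\lfloor n/L\rfloor$. Let $J$ be the number of jumps in the first $k+2$ rounds, and $\Pi$ the product of the weights chosen in the other rounds among them. Then $\beta_n^\eps(F,x)\le LJ+c(k+2)$. Also $\la(B(x,2^{-n}))\ge\Pi$, since $10r_{k+2}<2^{-n}$. Therefore
$$2^{-pT_{k+2}}=\Pi^p\,2^{-LJ/\eps}\le\la(B(x,2^{-n}))^p\;2^{-\beta_n^\eps(F,x)/\eps+\eps n/4+O(1)}.$$
So \eqref{win} implies \eqref{main} for large $n$, at every $x\in F$. This contradicts the choice of $\eps,\varphi,\nu$.
\end{proof}

\subsection{Construction of the weights}

Fix a winning strategy for Chooser. All positions below follow it. Let $h$ be a position after $k$ rounds, ending at $y_k$. For $y\in B(y_k,4r_k)$ let $t_h(y)$ be the supremum of $t_i$ over all offers at $h$ to which Chooser replies with an index $i$ such that $u_i=y$. If there are none, let $t_h(y)=0$.

Every $k$-chain at $y_k$ satisfies $\sum_it_h(u_i)\ge1$. Otherwise Builder could offer it with weights $t_i>t_h(u_i)$, and any reply would contradict the definition of $t_h$. Put
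$$c_h(y)=\min\{A,\ 1+\log(1/t_h(y))\}\in[1,A].$$
Then
\begin{equation}\label{admissible}
\sum_i2^{-c_h(u_i)}\ge\frac12\qquad\text{for every $k$-chain at }y_k.
\end{equation}
Moreover, by a jump or a suitable offer, $h$ can be continued by one round of cost at most $c_h(y)$ which ends at $y$. Fix such a continuation and call it $h*y$.

A point can be reached from many positions, and we have to select one of them. We do this with a point-finite cover, of the kind used in the proof of Aharoni's embedding theorem \cite{Ah}. Let $z_1,z_2,\dots$ be dense in $X$. For $k\in\bZ$ define
$$\tau_{k,i}(y)=\min\Big\{4-\frac{d(y,z_i)}{r_k},\ \ \min_{j<i}\frac{d(y,z_j)}{r_k}-1\Big\},$$
where the inner minimum is $+\infty$ for $i=1$. These functions are $1/r_k$-Lipschitz. For fixed $y$ and $k$ only finitely many of them are positive at $y$, because some $z_j$ is within $r_k$ of $y$. The first $i$ with $d(y,z_i)\le\frac52r_k$ has $\tau_{k,i}(y)\ge3/2$. We call it the \textit{deep index} of $y$ at level $k$.

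We now define numbers $e_k(y)$ for $k\in\bZ$, and positions $h_k(y)$ ending at $y$ for $k\ge0$. For $k\le0$ let $e_k(y)=k$, and let $h_0(y)$ be the opening move $y$. For $k\ge0$ and $\tau_{k,i}(y)>0$ put
$$c_{k,i}(y)=\begin{cases}c_{h_k(z_i)}(y),&\tau_{k,i}(y)\ge1,\\ A+4A(1-\tau_{k,i}(y)),&0<\tau_{k,i}(y)<1.\end{cases}$$
Then define
$$e_{k+1}(y)=\min\{e_k(z_i)+c_{k,i}(y):\ \tau_{k,i}(y)>0\},\qquad h_{k+1}(y)=h_k(z_i)*y,$$
where $i$ is the least minimizing index. By induction, the total cost of $h_k(y)$ is at most $e_k(y)$.

\begin{lemma}\label{weights}
For all $k\in\bZ$ and $y,y'\in X$:
\begin{itemize}
\item[(i)] $|e_k(y)-e_k(y')|\le2A$ if $d(y,y')\le10r_k$;
\item[(ii)] if $k\ge0$, the minimizing index in the definition of $e_{k+1}(y)$ has $\tau_{k,i}(y)\ge1/2$;
\item[(iii)] $e_{k+1}(y)\le e_k(y)+3A$, and $e_m(y)\ge e_k(y)+(m-k)-2A$ for $m\ge k$.
\end{itemize}
\end{lemma}

\begin{proof}
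For $k\le0$, (i) is trivial. Assume (i) for some $k\ge0$. Let $i$ be the minimizing index for $y$ and $i_0$ its deep index. As $d(z_i,z_{i_0})<8r_k$,
$$e_k(z_i)+c_{k,i}(y)\le e_k(z_{i_0})+A\le e_k(z_i)+3A.$$
So $c_{k,i}(y)\le3A$, which gives (ii). If $d(y,y')\le10r_{k+1}$, then $\tau_{k,i}(y')\ge\tau_{k,i}(y)-10/N>0$, and
$$c_{k,i}(y')\le A+4A(1-\tau_{k,i}(y))^++40A/N\le c_{k,i}(y)+2A.$$
Thus $e_{k+1}(y')\le e_{k+1}(y)+2A$. By symmetry, (i) holds for $k+1$.

The first inequality in (iii) is trivial for $k<0$. For $k\ge0$ it follows from $e_{k+1}(y)\le e_k(z_{i_0})+A$ and (i). For the second, note that $c_{k,i}\ge1$. So $e_m(y)\ge m$, which settles the case $k\le0$. If $k>0$ and $y_k$ is the point of $h_m(y)$ after $k$ rounds, then $e_m(y)\ge e_k(y_k)+m-k$ and $d(y,y_k)<5r_k$. Now use (i).
\end{proof}

\begin{lemma}\label{konig}
For every $x\in X$ there are infinitely many $n$ such that, with $k=\lfloor n/L\rfloor$,
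$$2^{-pe_k(x)}\le2^{\Phi_n(x)-\eps n/4}\,\nu(B(x,2^{-n})).$$
\end{lemma}

\begin{proof}
Let the position $h_m(x)$ pass through $y_0,\dots,y_m=x$. Its initial segments are the positions $h_k(y_k)$. For $k<m$ we have $y_k=z_i$, where $\tau_{k,i}(y_{k+1})\ge1/2$. As $d(x,y_{k+1})<5r_{k+1}$, this gives $\tau_{k,i}(x)>0$. So, as $m$ varies, only finitely many initial segments of each length occur.

By K\"onig's lemma there is an infinite play whose initial segments are positions $h_k(y_k)$ with $d(x,y_k)<5r_k$. Its limit is $x\in X$. Chooser wins this play, so \eqref{win} fails for infinitely many $n$. Finally, Lemma \ref{weights} gives $T_{k+2}\le e_{k+2}(y_{k+2})\le e_k(x)+8A$, and the factor $2^{8pA}$ is less than $2^{\eps n/4}$ for large $n$.
\end{proof}

\subsection{Construction of the metric}

A \textit{vertex} is a pair $(v,k)\in X\times\bZ$. It has level $k$, radius $3r_k$ and weight $w_k(v)=2^{-e_k(v)}$. Let $\rho(x,y)$ be the infimum of the total weight of finite sequences of vertices such that consecutive balls $B(v,3r_k)$ meet, the first contains $x$ and the last contains $y$. Then $\rho$ is a pseudometric, and
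\begin{equation}\label{rhoupper}
\rho(x,y)\le w_k(x)\qquad\text{if }d(x,y)<3r_k.
\end{equation}

\begin{lemma}\label{rholower}
If $d(x,y)>r_k$, then $\rho(x,y)\ge2^{-4A}w_k(x)$.
\end{lemma}

\begin{proof}
A \textit{$j$-path} is a sequence which begins with $x$, ends with $y$, and has between them finitely many vertices of level at most $j$, such that the distance between consecutive terms is at most the sum of their radii plus $r_j$. Here $x$ and $y$ have radius and weight $0$. Every sequence in the definition of $\rho(x,y)$ gives a $j$-path for all large $j$. We claim that a $j$-path can be turned into a $(j-1)$-path without increasing its weight.

Put $r=r_{j-1}$. Consider a maximal run of consecutive vertices of level $j$. Its steps are at most $7r_j$. Let $a,a'$ be the terms just before and after it, with radii $R,R'$. Cut the run into \textit{pieces}: each piece starts at the first unused vertex $v$, and ends at the first later vertex whose distance from $v$ is at least $r/4$. This may leave a remainder, which lies within $r/4$ of its first vertex. Delete the remainder. Replace each piece by the vertex $(u,j-1)$, where $u=z_i$ and $i$ is the deep index of $v$ at level $j-1$. Thus $d(u,v)\le\frac52r$.

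Do this for every run. The result is a $(j-1)$-path, by the following estimates and $N\ge512$.
\begin{itemize}
\item The first new vertex is within $R+4r_j+\frac52r$ of $a$.
\item Consecutive new vertices are within $5r+r/4+14r_j$ of each other.
\item The last new vertex is within $3r+18r_j+R'$ of $a'$.
\item If the run has no piece, then $d(a,a')\le R+R'+8r_j+r/4$.
\end{itemize}

To compare weights, cut a piece in two just after the first vertex at distance at least $r/10$ from $v$. The ends of the second part are at distance at least $r/4-r/10-14r_j\ge r/10$. The whole piece lies within $r/2$ of $v$, so $\tau_{j-1,i}\ge1$ on it. Hence both parts are $(j-1)$-chains at $u$. If $j\ge1$, each vertex $v'$ of the piece has $e_j(v')\le e_{j-1}(u)+c_{h_{j-1}(u)}(v')$. By \eqref{admissible}, each part then has weight at least $w_{j-1}(u)/2$. If $j\le0$, each single vertex has this weight. So the piece weighs at least $w_{j-1}(u)$, and the claim follows.

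Repeating the reduction, we arrive at a $k$-path. It contains a vertex, because $d(x,y)>r_k$. Its first vertex $(v,m)$ has $m\le k$ and $d(x,v)\le4r_m$. By Lemma \ref{weights}, $w_m(v)\ge2^{-2A}w_m(x)\ge2^{-4A}w_k(x)$.
\end{proof}

By \eqref{rhoupper} and Lemmas \ref{rholower} and \ref{weights},
$$2^{-7A}w_k(x)\le\rho(x,y)\le w_k(x)\qquad\text{if }r_{k+1}<d(x,y)\le r_k,$$
and
$$2^{-3A(m-k)}\le\frac{w_m(x)}{w_k(x)}\le2^{2A-(m-k)}\qquad\text{if }m\ge k.$$
Hence $\rho$ is a power quasisymmetric metric. For $k=\lfloor n/L\rfloor$ we have $2^{1-n}<3r_k$. So \eqref{rhoupper} and Lemma \ref{konig} give \eqref{small} with $\gamma=\eps/4$, and Lemma \ref{cover} completes the proof of Proposition \ref{upper}.\qed

\section{Conformal dimension of subsets of the line}\label{Line}

Fix a penalty $\varphi$ and consider the condition
\begin{equation}\label{predict}
\inf_{x\in E}\limsup_{n\to\infty}\frac{\err_n(x)+\Phi_n(x)}n=0\qquad\text{for every predictor.}
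\end{equation}
Condition (c) of Theorem \ref{C} is the case $\varphi=0$. By the \textit{children} of a dyadic interval of length $r_k$ we mean its $N$ dyadic subintervals of length $r_{k+1}$.

\begin{proof}[Proof of Theorem \ref{C}]
Quasisymmetric maps of $\bR$ are power quasisymmetric, so (b) implies (a). The other assertions follow from the two steps below.

\medskip
\textit{Step 1. If \eqref{predict} fails, then $\confdim E=0$. If it fails for $\varphi=0$, then for every $p>0$ there is a quasisymmetric $g:\bR\to\bR$ with $\dim_Hg(E)\le p$.}

We use a measure of the type found in \cite{Tukia}. Let $\pi$ and $\gamma\in(0,1)$ be such that the upper limit in \eqref{predict} exceeds $\gamma$ at every point of $E$. Take $L\ge4/\gamma$. For a dyadic interval $I$ of length $r_k$, $k\ge0$, let $I^*$ be the child reached by passing to the second quarter of $I$ and then following $\pi$ for $L-2$ steps. It is neither the first nor the last child. Let $m_k(x)$ be the number of $j<k$ with $x\notin I_{jL}(x)^*$. Then $\err_{kL}(x)\le2k+Lm_k(x)$. So for every $x\in E$,
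\begin{equation}\label{miss}
Lm_k(x)+\Phi_{kL}(x)\ge\gamma kL/2\qquad\text{for infinitely many }k.
\end{equation}

Let $0<\theta\le1/N$. Define a measure $\omega$ as follows. Each interval $[i,i+1)$ has mass $1$. Each child of $I$ other than $I^*$ receives $\theta\omega(I)$, and $I^*$ receives the rest. Adjacent intervals of length $r_k$ have mass ratio at most $1/\theta$. This is clear for siblings, and otherwise the ratio equals that of their parents. So $\omega$ is doubling and $g(x)=\int_0^xd\omega$ is quasisymmetric. Also
$$|g(x)-g(y)|\le3\theta^{m_k(x)-2}\qquad\text{if }|x-y|<2r_k.$$

Let $\nu,\kappa$ be given by Lemma \ref{packing} for $E$. Choose $K$ with $K\gamma/2>\kappa+1$, and then $\theta$ with $\theta^p\le2^{-KL}$. By \eqref{miss}, the metric $|g(x)-g(y)|$ on $E$ satisfies \eqref{small} with the penalty $K\varphi$, with $1$ in place of $\gamma$, and with $n=kL$ for infinitely many $k$. Lemma \ref{cover} finishes the step.

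\medskip
\textit{Step 2. If $\dim_Hf(E)<1$ for a quasisymmetric $f$, then \eqref{predict} fails for some $\varphi$. If $f$ is power quasisymmetric, it fails for $\varphi=0$.}

Extend $f$ to $\overline E$. Every set lies in a Borel set of the same Hausdorff dimension. So there is a Borel set $G$ with $E\subset G\subset\overline E$ and $\dim_Hf(G)<1$. The sums $\Phi_n$ for $G$ and for $E$ agree on $E$. By the first half of the proof of Theorem \ref{B}, there are $\eps$ and $\varphi$ for which no nonempty compact $F\subset G$ satisfies \eqref{sparse}. In the power case $\varphi=0$.

Take $L$ with $3+\log(1/\eps)\le\eps L/2$, and consider the following game. Builder picks an interval $[i,i+1)$. In each round he either jumps to a child of the current interval, or lets Chooser pick a child. Let $J_k$ be the number of jumps in the first $k$ rounds, and $x$ the point to which the intervals shrink. Builder wins if
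$$x\in G\qquad\text{and}\qquad\limsup_{k\to\infty}\frac{LJ_k+\Phi_{kL}(x)}{kL}\le\frac\eps2.$$

Suppose that Builder has a winning strategy, and let $F\subset G$ be the compact set of its outcomes. If round $j$ of a play with outcome $x$ is not a jump, then $F$ meets the closure of every child of the current interval. So a sequence in $F$ with steps at most $2r_{j+1}$ leads from $x$ to distance at least $r_j/4$. Hence $(jL,(j+1)L]$ contains at most $3+\log(1/\eps)$ breaks. Therefore $\beta^\eps_{kL}(F,x)\le LJ_k+\eps kL/2$, and $F$ satisfies \eqref{sparse}. This is a contradiction.

So Chooser has a winning strategy. Attach to each dyadic interval $I$ of length $r_k$ the position in which Builder has steered to $I$, jumping only when Chooser's reply would have been a child not containing $I$. Let $I^*$ be Chooser's reply at this position. Define a predictor which, starting from $I$, leads to $I^*$ in $L$ steps, and is arbitrary on the intervals off this route. For $x\in E$, the positions attached to the intervals $I_{kL}(x)$ form a play with outcome $x$ and with $J_k\le\err_{kL}(x)$. Chooser wins this play. So the upper limit in \eqref{predict} is at least $\eps/(2L)$ at every $x\in E$.
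\end{proof}

\begin{corollary}\label{null}
Every set $E\subset\bR$ of conformal dimension $1$ has a subset of zero length and conformal dimension $1$.
\end{corollary}

\begin{proof}
Let $W$ be the set of $x$ such that, for some $q\ge1$, the digit $1$ has upper frequency at most $1/4$ among the binary digits of $x$ in the places $q,2q,3q,\dots$ By the law of large numbers, $W$ has zero length. Let $E'$ be the union of $E\cap W$ and a countable dense subset of $E$. The sums $\Phi_n$ for $E'$ and for $E$ agree on $E'$.

Given $\pi$, $\varphi$ and $q$, let $\pi'$ predict the digit $0$ in the places divisible by $q$ and agree with $\pi$ elsewhere. By Theorem \ref{C} there is $x\in E$ at which the upper limit in \eqref{predict} for $\pi'$ is less than $1/(4q)$. Then $x\in W$, and the upper limit for $\pi$ at $x$ is at most $2/q$. As $q$ is arbitrary, $E'$ satisfies \eqref{predict} for every $\varphi$.
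\end{proof}

\end{document}
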